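\documentclass{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\bK}{\boldsymbol{K}}
\newcommand{\Kam}{\bK^{\rm am}}
\newcommand{\Kje}{\bK^{\rm je}}
\newcommand{\subm}{\prec_{\bK}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathsf{P}}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Fail}{Fail}
\DeclareMathOperator{\Hanf}{Hanf}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\dag\medskip}

\title{Hanf Numbers for Amalgamation and Measurable Cardinals}
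\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

One expects a property of an abstract elementary class (AEC), however erratic in small cardinals, to settle down eventually. For the existence of models this is correct, because existence passes from a cardinal to the smaller ones. Amalgamation and joint embedding have no such evident monotonicity. This paper shows that their eventual behavior is governed exactly by measurable cardinals.

Grossberg \cite[Conjecture 9.3]{Gro} conjectured that for each $\chi$ there is a cardinal $\mu$ such that every AEC with L\"owenheim-Skolem number $\chi$ and amalgamation in $\mu$ has amalgamation in all $\lambda\geq\mu$. Baldwin and Boney \cite{BB} obtained a transfer theorem from a strongly compact cardinal $\kappa$: if $\LS(\bK)<\kappa$ and $\bK$ has one of AP, DAP, JEP, DJEP, NDJEP\footnote{See Definition \ref{props}.} on an interval $[\mu,\kappa)$, then $\bK$ has that property for all models of size at least $\mu$. Lieberman and Rosick\'y \cite{LR} reduced the hypothesis to $\delta$-strong compactness, for a $\delta$ depending on the class. In the other direction, Kolesnikov and Lambie-Hanson \cite{KLH} gave the lower bound $\beth_{\chi^+}$ for amalgamation. For joint embedding, Boney and Souldatos \cite{BoSo} showed that transfer from cofinally many cardinals below $\mu$ can hold only when $\mu$ is at least the first measurable above $\chi$.

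Write $m(\chi)$ for the least measurable cardinal above $\chi$, with $m(\chi)=\infty$ if there is none. We prove the following.

\begin{theorem}\label{main}
For each infinite $\chi$ there is $\Hanf(\chi)$, which is a cardinal if $m(\chi)<\infty$ and is $\infty$ otherwise, with the following property. If $\PP$ is any of AP, DAP, JEP, DJEP, NDJEP and $\mu>\chi$ is a cardinal, these are equivalent:
\begin{enumerate}
\item $\mu\geq\Hanf(\chi)$.
\item Every AEC with $\LS(\bK)\leq\chi$ that has $\PP$ in $\mu$ has $\PP$ in every $\lambda\geq\mu$.
\item Every AEC with $\LS(\bK)\leq\chi$ that has $\PP$ in cofinally many cardinals below $\mu$ has $\PP$ in every $\lambda\geq\mu$.
\end{enumerate}
Moreover:
\begin{itemize}
\item[(a)] If $\LS(\bK)\leq\chi$ and $\bK$ has $\PP$ in a single cardinal $\geq\Hanf(\chi)$, then $\bK$ has $\PP$ for all models of size $\geq m(\chi)$.
\item[(b)] Either $\Hanf(\chi)=m(\chi)$, or $\Hanf(\chi)$ is a singular cardinal above $m(\chi)$ of cofinality at most $2^{2^\chi}$.
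\item[(c)] $\Hanf(\chi)\leq\kappa$ for every $\chi^+$-strongly compact $\kappa$, and $\Hanf(\chi)<\kappa$ for every strongly compact $\kappa>m(\chi)$.
\end{itemize}
\end{theorem}

Thus {\em Grossberg's conjecture is equivalent to the existence of a proper class of measurable cardinals}. In particular it is false in $L$. The counterexamples below $m(\chi)$ are axiomatized by universal sentences of $L_{\chi^+,\omega}$. Both alternatives in (b) are consistent, relative to large cardinals (Section \ref{value}).

The hypothesis in the Baldwin--Boney theorem concerns a whole interval, and there the situation is different. A reflection argument removes the large cardinal altogether. When there are no measurables, our counterexamples show that this argument is optimal.

\begin{theorem}\label{interval}
Let $\kappa$ be an uncountable cardinal and $\PP$ one of the five properties. Consider the statement:
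\begin{itemize}
\item[$(*)_\kappa$] if $\LS(\bK)<\kappa$, $\aleph_0\leq\mu<\kappa$, and the AEC $\bK$ has $\PP$ on $[\mu,\kappa)$, then $\bK$ has $\PP$ for all models of size $\geq\mu$.
\end{itemize}
If $V_\kappa\prec_{\Sigma_2}V$, then $(*)_\kappa$ holds; so ZFC proves $(*)_\kappa$ for a closed unbounded class of $\kappa$. If there is no measurable cardinal, then conversely $(*)_\kappa$ implies $V_\kappa\prec_{\Sigma_2}V$.
\end{theorem}

The upper bound in Theorem \ref{main} comes from a simple observation. Above a measurable, ultrapowers enlarge any failure of amalgamation, so amalgamation transfers {\em downward} and Hanf's argument applies. The lower bound is the harder half. It is easy to code set theory into an AEC, but the coding tends to destroy amalgamation in all large cardinals; this happens to the example of \cite{BoSo}. We need amalgamation to fail where we choose and nowhere else. The next theorem provides this, by characterizing the possible spectra.

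\begin{theorem}[Proposition \ref{coding} and Theorem \ref{realization}]\label{spectra}
Let $F$ be a class of cardinals $\geq\chi$ and $\PP$ one of the five properties. These are equivalent:
\begin{enumerate}
\item $F$ is the class of $\lambda\geq\chi$ in which $\PP$ fails for some AEC with $\LS(\bK)\leq\chi$.
\item The same holds for a universal class with models in all cardinalities.
\item There are $PC\Gamma$ classes $\cC,\cD$, defined in vocabularies of size $\leq\chi$, such that $F$ consists of the sizes $\geq\chi$ of those members of $\cC$ that embed in no member of $\cD$.
\end{enumerate}
\end{theorem}

Since (3) does not mention $\PP$, the five properties have the same possible spectra. This is why they have the same Hanf number. In the last section we compare these results with the known examples and list some questions.

\subsection{Preliminaries}\label{prelim}

Throughout, $\chi$ is an infinite cardinal and $\LS(\bK)\geq|\tau(\bK)|+\aleph_0$. Adding empty predicates shows that it does not matter whether we require $\LS(\bK)\leq\chi$ or $\LS(\bK)=\chi$. For background see \cite{Bal} and \cite{Jech}. Recall that a set carries a nonprincipal $\chi^+$-complete ultrafilter iff its size is at least $m(\chi)$. A cardinal $\kappa>\chi$ is {\em $\chi^+$-strongly compact} if for all $\lambda\geq\kappa$ there is a fine $\chi^+$-complete ultrafilter on $P_\kappa\lambda$; this implies $\kappa\geq m(\chi)$.

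A {\em universal class} is a class of structures closed under isomorphism, substructure and directed union. Ordered by substructure, it is an AEC with L\"owenheim-Skolem number $|\tau|+\aleph_0$.

\begin{definition}\label{props}
Let $\bK$ be an AEC.
\begin{enumerate}
\item An {\em instance} of AP or DAP is a triple $M_0\subm M_1,M_2$ with $M_1\cap M_2=M_0$. An instance of JEP, DJEP or NDJEP is a pair of disjoint models $M_1,M_2$.
\item A {\em solution} is a pair of $\bK$-embeddings $f_\ell:M_\ell\to N$ that agree on $M_1\cap M_2$. For the disjoint properties DAP and DJEP, we require that $f_1(x)=f_2(y)$ only if $x=y$. For the nearly disjoint property NDJEP, we require that $f_1(x)=f_2(y)$ only if $x$ is the value of a closed term.
\item $\bK$ has $\PP$ {\em on} a class $X$ of cardinals if every instance whose models have sizes in $X$ has a solution. It has $\PP$ {\em in} $\lambda$ if it has $\PP$ on $\{\lambda\}$.\footnote{Some authors also require a model of size $\lambda$. This does not affect Theorem \ref{main}: our examples have models of all sizes, and $m(\chi)$ exceeds the Hanf number for existence.}
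\item $\Fail_\PP(\bK)$ is the class of $\lambda\geq\chi$ in which $\bK$ does not have $\PP$.
\end{enumerate}
\end{definition}

As usual, $EC(T,\Gamma)$ is the class of models of the first order theory $T$ omitting each of the partial types in $\Gamma$.

\begin{definition}\label{problem}
\begin{enumerate}
\item A {\em $\chi$-class} is the class of $\tau$-reducts of some $EC(T,\Gamma)$ whose vocabulary contains $\tau$ and has size $\leq\chi$. It is {\em small} if we can take $|\Gamma|\leq\chi$.
\item An {\em embedding problem} is a pair $(\cC,\cD)$ of $\chi$-classes in the same vocabulary $\tau$, consisting of relation symbols of positive arity. It is small if both classes are. A $\tau$-structure is {\em embeddable} if it embeds in a member of $\cD$.
\item The {\em spectrum} of $(\cC,\cD)$ is the class of $\lambda\geq\chi$ such that some member of $\cC$ of size $\lambda$ is not embeddable. We call such classes {\em $\chi$-spectra}.
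\end{enumerate}
\end{definition}

Up to renaming symbols there are at most $2^{2^\chi}$ embedding problems. Each $\chi$-class is closed under $\chi^+$-complete ultraproducts, since a type has at most $\chi$ formulas. Each satisfies the downward L\"owenheim-Skolem theorem for cardinals $\geq\chi$. By Chang's translation (see \cite{Bal}), the reducts of the models of an $L_{\chi^+,\omega}$-sentence form a small $\chi$-class.

Let $\cD$ be a $\chi$-class in a relational vocabulary $\tau$. Add Skolem functions and replace constants by constant unary functions. This gives a vocabulary $\tau_\cD\supseteq\tau$ of size $\leq\chi$, with no $0$-ary symbols, and a class $\cD^*$ of nonempty $\tau_\cD$-structures whose $\tau$-reducts are exactly the members of $\cD$. The class $\cD^*$ is closed under isomorphism, nonempty substructure and directed union. If $\cD$ is small, then $\cD^*$ is axiomatized by a universal sentence of $L_{\chi^+,\omega}$.

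We will need to describe an embedding into $\cD$ one finite piece at a time. Write $[A]$ for the set of nonempty finite subsets of $A$.

\begin{definition}\label{chart}
Fix an embedding problem. A {\em chart} on a $\tau$-structure $A$ with {\em domain} $Z\subseteq[A]$ is a family $\langle q_u:u\in Z\rangle$ such that:
\begin{enumerate}
\item $q_u$ is the complete quantifier-free $\tau_\cD$-type, in variables $\langle x_a:a\in u\rangle$, of a tuple from a member of $\cD^*$;
\item $q_u$ contains the quantifier-free $\tau$-type of $\langle a:a\in u\rangle$ in $A$;
\item if $u\subseteq v$ are both in $Z$, then $q_u\subseteq q_v$.
\end{enumerate}
The chart is {\em total} if $Z=[A]$.
\end{definition}

Note that $Z$ is arbitrary, and that nothing is required of incomparable $u$ and $v$. A chart is coded by at most $\chi$ relations: for each quantifier-free $\varphi$, let $S_\varphi(a_1,\dots,a_n)$ say that the $a_i$ are distinct, that $u=\{a_1,\dots,a_n\}\in Z$, and that $\varphi(x_{a_1},\dots,x_{a_n})\in q_u$. An indexed family of charts is coded by giving $S_\varphi$ extra arguments.

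\begin{lemma}\label{charts}
Let $A$ be a nonempty $\tau$-structure. If $A$ is embeddable, it has a total chart. Conversely, if the domains of finitely many charts cover $[A]$, then $A$ is embeddable.
\end{lemma}

\pf For the first part, embed $A$ in a member of $\cD^*$ and take the types of its finite subsets.

For the second, one of the domains $Z$ is cofinal in $([A],\subseteq)$. Otherwise choose for each domain a finite set contained in none of its members; the union of these sets lies in no domain. For $u\in Z$, let $D_u\in\cD^*$ be generated by a realization of $q_u$. By (3), the $D_u$ form a directed system under the embeddings that match generators. Its limit is in $\cD^*$, and by (2) the generators form a copy of $A$. \eop

\section{Ultraproduct arguments}\label{ultra}

In this section $m=m(\chi)<\infty$ and $U$ is a nonprincipal $m$-complete ultrafilter on $m$. Iterating ultrapowers by such a $U$ is a familiar device in infinitary model theory; see Kolman and Shelah \cite{KoSh}. The idea of enlarging a triple that cannot be amalgamated appears, for coloring classes, in \cite[Section 2]{KLH}.

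\begin{lemma}\label{stretch}
Let $M\in EC(T,\Gamma)$, in a vocabulary of size $\leq\chi$, and let $m\leq|M|\leq\lambda$. Then $M$ has an elementary extension $N\in EC(T,\Gamma)$ of size $\lambda$ such that each unary predicate with at least $m$ elements in $M$ has $\lambda$ elements in $N$.
\end{lemma}

\pf Form a continuous elementary chain $\langle M_\alpha:\alpha\leq\lambda\rangle$ with $M_0=M$ and $M_{\alpha+1}=M_\alpha^m/U$. Every $M_\alpha$ omits $\Gamma$. An injection of $m$ into $M_\alpha$ represents a new element of $M_{\alpha+1}$. So the universe and each of the given predicates grow at every step, and have at least $\lambda$ elements in $M_\lambda$. Take a suitable elementary submodel of $M_\lambda$ containing $M$. \eop

If the $\chi$-spectrum $F$ has a member $\geq m$, let $\lambda_F$ denote the least one.

\begin{lemma}\label{shape}
Let $F$ be a $\chi$-spectrum.
\begin{enumerate}
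\item If $\lambda_F$ exists, then $F$ contains every cardinal $\geq\lambda_F$.
\item $m\notin F$ iff cofinally many cardinals below $m$ are not in $F$.
\item If $\kappa$ is $\chi^+$-strongly compact and $\lambda_F$ exists, then $\lambda_F\leq\kappa$.
\end{enumerate}
\end{lemma}

\pf Let $F$ be the spectrum of $(\cC,\cD)$.

(1): An extension of a nonembeddable structure is nonembeddable. Apply Lemma \ref{stretch}.

(2): Suppose $m\notin F$, and let $j:V\to W$ be the ultrapower by $U$. We may assume that the theories and types defining $\cC$ and $\cD$ lie in $V_m$, so $j$ fixes them. By L\"owenheim-Skolem, the statement $m\notin F$ depends only on $V_{m+1}$, so it holds in $W$. Hence for each $\alpha<m$, $W$ has a cardinal between $\alpha$ and $j(m)$ outside the spectrum. Now use elementarity.

Conversely, let $A\in\cC$ have universe $m$. For each $\alpha<m$ choose a substructure $A_\alpha\in\cC$ of $A$ that includes $\alpha$ as a subset and whose size is $\geq\chi$ and outside $F$. Choose embeddings $f_\alpha:A_\alpha\to D_\alpha\in\cD$. Each $a\in A$ lies in $U$-almost every $A_\alpha$, so $a\mapsto[\alpha\mapsto f_\alpha(a)]_U$ embeds $A$ in $\prod D_\alpha/U\in\cD$.

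(3): This is the argument of \cite[Section 2]{BB}. Suppose $\kappa\notin F$ and $A\in\cC$ has size $\geq\kappa$. Each $x\in P_\kappa A$ is contained in a substructure from $\cC$ of size $\kappa$, which is embeddable. Combine the embeddings as in (2), using a fine $\chi^+$-complete ultrafilter on $P_\kappa A$. So $F$ has no member $\geq\kappa$, and by (1) $\lambda_F$ does not exist. \eop

\begin{definition}\label{hanfdef}
$\Hanf(\chi)$ is the supremum of $m(\chi)$ and all the cardinals $\lambda_F$, for $F$ a $\chi$-spectrum. If $m(\chi)=\infty$, we put $\Hanf(\chi)=\infty$.
\end{definition}

The supremum exists because there is only a set of embedding problems. The next lemma shows that it is not attained unless it equals $m$.

\begin{lemma}\label{stepup}
If $\lambda_F>m$, there is a $\chi$-spectrum $F'$ with $\lambda_F<\lambda_{F'}\leq2^{\lambda_F}$.
\end{lemma}

\pf Let $F$ be the spectrum of $(\cC,\cD)$ and put $\lambda=\lambda_F$. Add a ternary relation symbol $\pi$. Let $\cC'$ consist of the $(A,\pi)$ such that $A\in\cC$ and each $\pi_z=\{(x,y):\pi(z,x,y)\}$ is a partial injection. Let $\cD'$ consist of the structures $(B,\pi)$ admitting a linear order $<$ such that, for all $z,b\in B$, the $\tau$-structure
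$$B_{z,b}=\{x:\pi(z,x,y)\text{ for some }y<b\}$$
has a total chart. Both are $\chi$-classes. Let $F'$ be the spectrum of $(\cC',\cD')$.

Suppose $(A,\pi)\in\cC'$ and $m\leq|A|\leq\lambda$. Order $A$ in type $|A|$. Each $A_{z,b}$ has size $<\lambda$, so it lies in a member of $\cC$ with size in $[m,\lambda)$. That structure is embeddable, so $A_{z,b}$ has a total chart. Thus $(A,\pi)\in\cD'$, and $F'$ misses $[m,\lambda]$.

Now take a nonembeddable $A\in\cC$ of size $\lambda$ and, by Lemma \ref{stretch}, an extension $A'\in\cC$ of size $2^\lambda$. Let $\langle\pi_z:z\in A'\rangle$ list all injections from $A$ to $A'$. Suppose that $(A',\pi)\subseteq(B,\pi)\in\cD'$, with order $<$. A linear order in which each point has fewer than $\lambda$ predecessors has size at most $\lambda$. So some $b\in A'$ has at least $\lambda$ predecessors in $A'$, and some $\pi_z$ maps $A$ into them. Then $A\subseteq B_{z,b}$ has a total chart, contrary to Lemma \ref{charts}. Hence $2^\lambda\in F'$. \eop

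\section{Syntactic Constructions}

We now translate between AECs and embedding problems in both directions, and then produce embedding problems with prescribed spectra. No large cardinal is assumed.

\subsection{From AECs to embedding problems}

We use Shelah's presentation theorem in the form stated in \cite[Section 3.1]{BB}.

\begin{fact}\label{pres}
Let $\bK$ be an AEC with $\LS(\bK)\leq\chi$. There is a class $\bK^*=EC(T_1,\Gamma_1)$, in a vocabulary $\tau_1\supseteq\tau(\bK)$ of size $\leq\chi$, such that:
\begin{enumerate}
\item the nonempty members of $\bK$ are the $\tau(\bK)$-reducts of members of $\bK^*$;
\item each $\tau_1$-embedding between members of $\bK^*$ is a $\bK$-embedding of their reducts;
\item when $M\subm N$, each expansion of $M$ in $\bK^*$ is a substructure of some expansion of $N$ in $\bK^*$.
\end{enumerate}
\end{fact}

\begin{prop}\label{coding}
If $\LS(\bK)\leq\chi$, then $\Fail_\PP(\bK)$ is a $\chi$-spectrum. If $m(\chi)<\infty$ and $\Fail_\PP(\bK)$ has no member $\geq m(\chi)$, then $\bK$ has $\PP$ for all models of size $\geq m(\chi)$.
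\end{prop}

\pf Let $\tau$ consist of unary predicates $U_0,U_1,U_2$ and two copies of $\tau_1$, with functions replaced by their graphs. A {\em code} is a $\tau$-structure with universe $U_1\cup U_2$ such that $U_0=U_1\cap U_2$ and the $\ell$th copy of $\tau_1$ makes $U_\ell$ into a model $M^*_\ell\in\bK^*$. For the joint embedding properties we require $U_0=\emptyset$. For the amalgamation properties we require that $U_0$ be the universe of a substructure of each $M_\ell^*$, and that these two substructures lie in $\bK^*$ and have the same $\tau(\bK)$-reduct.

The codes form a class $EC(T,\Gamma)$. By Fact \ref{pres}, each code presents an instance of $\PP$, and each instance with nonempty models has a code. Let $\cC$ be the class of codes of instances whose models all have the same size. Naming bijections shows that $\cC$ is a $\chi$-class.

Let $\cD$ consist of the $\tau$-structures $B$ in which each $U_\ell$ carries a model $B_\ell\in\bK^*$ ($\ell=1,2$), and for which there are
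\begin{itemize}
\item $N_1,N_2\in\bK^*$ with a common $\tau(\bK)$-reduct, whose universe is a subset of $B$, and
\item $\tau_1$-embeddings $f_\ell:B_\ell\to N_\ell$ that agree on $U_1\cap U_2$ and satisfy the disjointness requirement of $\PP$, if there is one.
\end{itemize}
Naming the $N_\ell$ and $f_\ell$ shows that $\cD$ is a $\chi$-class.

A code is embeddable iff its instance has a solution. Indeed, if the code is a substructure of $B\in\cD$, then the restrictions of the $f_\ell$ are a solution by Fact \ref{pres}(2). Conversely, given a solution $f_\ell:M_\ell\to N$, Fact \ref{pres}(3) gives expansions $N_\ell\in\bK^*$ of $N$ such that $f_\ell:M^*_\ell\to N_\ell$ is a $\tau_1$-embedding. Adding $|N|$ new points to the code, outside all predicates, yields a member of $\cD$. So $\Fail_\PP(\bK)$ is the spectrum of $(\cC,\cD)$.

Finally, suppose an instance with no solution has all its models of size $\geq m(\chi)$. Lemma \ref{stretch} extends a code for it to a member of $\cC$, which is not embeddable and has size $\geq m(\chi)$. \eop

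\subsection{The realization theorem}

\begin{theorem}[Realization Theorem]\label{realization}
Let $F$ be the spectrum of an embedding problem $(\cC,\cD)$, and let $\PP$ be one of the five properties. There is a universal class $\bK$, in a vocabulary of size $\leq\chi$ and with models in all cardinalities, such that
\begin{enumerate}
\item $\bK$ fails $\PP$ in every $\lambda\in F$, and
\item $\bK$ has $\PP$ on $\{\lambda\geq\chi:\lambda\notin F\}$.
\end{enumerate}
If the problem is small, $\bK$ is axiomatized by a universal sentence of $L_{\chi^+,\omega}$. If $\PP$ is AP or DAP, then $\bK$ also has DJEP for all models, and so has no maximal models.
\end{theorem}

We build a class $\Kam$ for the two amalgamation properties and a class $\Kje$ for the other three.

The idea behind $\Kam$ is as follows. The class $\cC^*$ may have no amalgamation at all. We therefore allow a model to violate the axioms of $\cC^*$, provided it contains a point of a new sort $E$. Each such point colors the finite sets with two colors. The points are arranged in a tree, and adjacent points must supply a chart on the sets where their colors differ. If the base of a triple contains a point of $E$, amalgamation requires no new charts, since colors can be copied from the base. If it does not, the two trees have to be joined, and this is the one place where the embedding problem must be solved.

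In both classes, on any tuple for which we do not specify an interpretation, relations are false and functions return their first argument.

\begin{definition}\label{kam}
A member of $\Kam$ is partitioned into sorts $A$ and $E$, either of which may be empty, and carries the following structure.
\begin{enumerate}
\item $A$ is an arbitrary $\tau_\cC$-structure.
\item For each $n\geq1$ there is a function $w_n:A^n\to A\cup E$. If $w_n(\bar a)\in A$, then the $\tau_\cC$-substructure generated by $\bar a$ is in $\cC^*$.
\item $E$ is a tree, that is, a connected acyclic graph. For distinct $e,e'\in E$, a function $s(e,e')$ gives the neighbor of $e$ on the path to $e'$.
\item Each $e\in E$ carries a coloring $c_e:[A]\to\{0,1\}$, coded by relations.
\item Each edge $\{e,e'\}$ carries a chart on $A\restriction\tau$, coded by relations $S_\varphi(e,e',\bar a)$, whose domain is
$$\Delta(e,e')=\{u\in[A]:c_e(u)\neq c_{e'}(u)\}.$$
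\end{enumerate}
\end{definition}

A subset of $E$ closed under $s$ is a subtree, and charts restrict to substructures. So $\Kam$ is closed under substructure. Each clause is preserved by directed unions, so $\Kam$ is a universal class. Taking $A=\emptyset$ gives models of all sizes. If $E=\emptyset\neq A$, then clause (2) puts every finitely generated substructure of $A$ in $\cC^*$, and so $A\in\cC^*$.

Suppose the problem is small. The condition in (2) is then the conjunction of all term instances of the axioms of $\cC^*$. Likewise, Definition \ref{chart}(1) says that $q_u$ is complete and consistent and satisfies all term instances of the axioms of $\cD^*$. Connectedness says that iterating $s(\cdot,e')$ along edges leads from $e$ to $e'$ in finitely many steps. So $\Kam$ is axiomatized by a universal sentence of $L_{\chi^+,\omega}$.

\begin{claim}\label{amalgam}
Let $M_0\subseteq M_1,M_2$ be in $\Kam$, with $M_1\cap M_2=M_0$, and let $A_\ell,E_\ell$ be the sorts of $M_\ell$. Suppose that $E_0\neq\emptyset$ or that $A_0\restriction\tau$ has a total chart. Then the triple has a disjoint amalgam.
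\end{claim}

\pf We may assume that $E_1$ and $E_2$ are nonempty, since a model with $E=\emptyset$ can be extended by one new vertex with constant coloring. We define the amalgam $N$ on $M_1\cup M_2$.

{\em The tree.} If $E_0\neq\emptyset$, the union of the graphs $E_1$ and $E_2$ is a tree, since they meet in a common nonempty subtree. If $E_0=\emptyset$, add one new edge joining $E_1$ to $E_2$. In either case $E_1$ and $E_2$ are subtrees of the resulting tree $E$, and $s$ is determined. Let $r_\ell:E\to E_\ell$ send each vertex to the nearest vertex of $E_\ell$. Then:
\begin{equation}\label{retract}
\text{if an edge }\{e,e'\}\text{ of }E\text{ is not an edge of }E_\ell,\text{ then }r_\ell(e)=r_\ell(e').
\end{equation}

{\em The sort $A=A_1\cup A_2$.} Keep the given structure on $A_1$ and $A_2$. On a tuple $\bar a$ contained in neither, give the symbols of $\tau_\cC$ their default values and let $w_n(\bar a)$ be any element of $E$. Then clause (2) holds.

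{\em The colorings.} For $e\in E$ and $u\in[A]$, put
$$c_e(u)=\begin{cases}
c^{M_\ell}_e(u)&\text{if }u\subseteq A_0\text{ and }e\in E_\ell,\\
c^{M_\ell}_{r_\ell(e)}(u)&\text{if }u\subseteq A_\ell\text{ and }u\not\subseteq A_0,\\
0&\text{if }u\not\subseteq A_1\text{ and }u\not\subseteq A_2,
\end{cases}$$
where $\ell\in\{1,2\}$. This is well defined and extends the colorings of $M_1$ and $M_2$.

{\em The charts.} There are three kinds of edges $\{e,e'\}$.
\begin{itemize}
\item For an edge of $E_0$, we have $\Delta^N(e,e')=\Delta^{M_1}(e,e')\cup\Delta^{M_2}(e,e')$. The two given charts agree on subsets of $A_0$. Their union is a chart, because if $u\subseteq v$ are in its domain and $v\subseteq A_\ell$, then both are in the domain of the chart from $M_\ell$.
\item For an edge of $E_\ell$ that is not an edge of $E_0$, apply (\ref{retract}) to $E_{3-\ell}$. It gives $\Delta^N(e,e')=\Delta^{M_\ell}(e,e')$, and we keep the chart from $M_\ell$.
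\item The new edge exists only when $E_0=\emptyset$. By (\ref{retract}) for both sides, $\Delta^N(e,e')\subseteq[A_0]$. Restrict a total chart on $A_0$ to this set.
\end{itemize}
Thus $N\in\Kam$, and $M_1$ and $M_2$ are substructures of $N$. \eop

\begin{claim}\label{noamalgam}
$\Kam$ fails AP in every $\lambda\in F$.
\end{claim}

\pf Take $A\in\cC^*$ of size $\lambda$ with $A\restriction\tau$ not embeddable. Make it a model $M_0$ by putting $E=\emptyset$ and letting each $w_n$ be the first projection. Let $M_\ell=M_0\cup\{e_\ell\}$, where $c_{e_1}$ is constantly $0$ and $c_{e_2}$ is constantly $1$.

In an amalgam, the images of $e_1$ and $e_2$ are joined by a finite path. The color of each $u\in[A]$ changes along some edge of that path. So the charts on these edges, restricted to the image of $A$, have domains covering $[A]$. This contradicts Lemma \ref{charts}. \eop

\noindent{\bf Proof of Theorem \ref{realization} for AP and DAP:} Take $\bK=\Kam$. Claim \ref{noamalgam} gives (1). For (2), let $M_0$ have size $\geq\chi$ and outside $F$. If $E_0=\emptyset$, then $A_0\in\cC^*$ has that size, so its $\tau$-reduct is embeddable and has a total chart. Hence Claim \ref{amalgam} applies to every triple with base $M_0$. The same claim with $M_0=\emptyset$ gives DJEP. \eop

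The class for joint embedding is simpler.

\begin{definition}\label{kje}
A {\em bare block} is a member of $\cC^*$. A {\em marked block} is a structure $A\cup\{e\}$, where $A$ is empty or in $\cC^*$ and the {\em marker} $e$ carries a total chart on $A\restriction\tau$, coded by relations $S_\varphi(e,\bar a)$. The members of $\Kje$ are the single bare blocks and the disjoint unions of marked blocks. The vocabulary also has a predicate for the markers, an equivalence relation whose classes are the blocks, and a binary function that sends $(x,y)$ to the marker of the block of $x$ whenever $x$ and $y$ lie in different blocks.
\end{definition}

\noindent{\bf Proof of Theorem \ref{realization} for JEP, DJEP and NDJEP:} Take $\bK=\Kje$. A nonempty substructure of a block is a block. A substructure that meets two blocks contains the marker of every block it meets. So $\Kje$ is closed under substructure, and it is clearly closed under directed unions. In the small case it is axiomatized as above.

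A bare block whose size is $\geq\chi$ and outside $F$ has a total chart, so it extends to a marked block. Disjoint unions now give (2). For (1), let $A$ be a bare block of size $\lambda$ whose $\tau$-reduct is not embeddable, and let $M$ consist of $\lambda$ markers alone. A common extension has more than one block, so the image of $A$ lies in a marked block. Then $A$ has a total chart, a contradiction. \eop

\subsection{Second order spectra}\label{second}

Below the first measurable, a full $\omega$-model of second order logic has no proper elementary extension that is an $\omega$-model. Versions of this idea appear in Baldwin and Shelah \cite{BSh}, who credit Magidor, and in \cite{BoSo}. We combine it with the observation that {\em failure} of fullness is a $PC\Gamma$ condition.

Consider a vocabulary of size $\leq\chi$ containing a unary predicate $Q$ and constants $k_\xi$ for $\xi<\chi$. Call a structure {\em standard} if $\xi\mapsto k_\xi$ is a bijection from $\chi$ onto $Q$. Let $S$ be a second order theory in this vocabulary, with second order quantifiers ranging over binary relations.

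\begin{definition}
$\cH(S)$ is the class of two-sorted structures $(X,R)$ such that $X$ is standard, $R$ is a nonempty set of binary relations on $X$ (given by an extensional ternary relation), and $S$ holds when the second order quantifiers range over $R$. We use the relational vocabulary with one predicate for each first order formula having a free variable. A member is {\em full} if $R$ contains all binary relations on $X$.
\end{definition}

So $\cH(S)$ has the form $EC(T,\Gamma)$ with $|\Gamma|=1$, and embeddings between its members are elementary.

\begin{lemma}\label{filter}
Let $M\subseteq N$ be in $\cH(S)$, with $M$ full, and let $b\in X^N$. There is a $\chi^+$-complete ultrafilter $U_b$ on $X^M$ that contains $\varphi(M)\cap X^M$ for each formula $\varphi(x)$ over $M$ true of $b$.
\end{lemma}

\pf For $Y\subseteq X^M$, let $r_Y\in R^M$ be the identity relation on $Y$. Put $Y\in U_b$ iff $r_Y(b,b)$ holds in $N$. By elementarity, $U_b$ is an ultrafilter containing the required sets. A partition of $X^M$ into at most $\chi$ pieces is given by a function $f:X^M\to Q^M$, and $f\in R^M$. Since $N$ is standard, $f(b)=k_\xi$ in $N$ for some $\xi<\chi$. So the $\xi$th piece is in $U_b$. \eop

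\begin{prop}\label{sospec}
For each such $S$, the class
$$\{2^{|X|}:X\text{ is a standard model of }S\text{ and }|X|<m(\chi)\}$$
is the spectrum of a small embedding problem.
\end{prop}

\pf Let $\cC=\cH(S)$, and let $\cD$ consist of the members of $\cC$ that are not full. Naming a relation missing from $R$ shows that $\cD$ is a small $\chi$-class. Members of $\cD$ are trivially embeddable. So let $M=(X,R)$ be full. Then $X\models S$ and $|M|=2^{|X|}$, and every standard model of $S$ arises this way.

Suppose $|X|<m(\chi)$ and $M\subseteq N\in\cC$. For each $b\in X^N$ the ultrafilter $U_b$ is principal, so $b\in X$. Thus $X^N=X$, and then $R^N=R$ by fullness and extensionality. Hence $N=M$, and $M$ is not embeddable.

Suppose $|X|\geq m(\chi)$. Lemma \ref{stretch} gives an extension $N\in\cC$ with $|N|=|X^N|$. By Cantor's theorem $N$ is not full, so $M$ is embeddable. \eop

\begin{cor}\label{two}
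There are two small embedding problems whose spectra $F_0,F_1$ are disjoint and are both unbounded in $m(\chi)$.
\end{cor}

\pf The statements ``$|X|$ is a strong limit'' and ``$|X|=2^\kappa$ for a strong limit $\kappa$'' are expressible in second order logic. Proposition \ref{sospec} gives
\begin{align*}
F_0&=\{2^\kappa:\kappa\text{ is a strong limit and }\chi\leq\kappa<m(\chi)\},\\
F_1&=\{2^{2^\kappa}:\kappa\text{ is a strong limit and }\chi\leq2^\kappa<m(\chi)\}.
\end{align*}
They are unbounded in $m(\chi)$, which is inaccessible or $\infty$. They are disjoint because $2^\kappa<2^{2^\kappa}<\kappa'$ for strong limits $\kappa<\kappa'$. \eop

\section{Computing the Hanf Number}

\subsection{The transfer theorems}

\noindent{\bf Proof of Theorem \ref{main}:} Write $m=m(\chi)$ and $H=\Hanf(\chi)$. By Proposition \ref{coding} and Theorem \ref{realization}, the classes $\Fail_\PP(\bK)$ with $\LS(\bK)\leq\chi$ are exactly the $\chi$-spectra. We show that (2) and (3) both fail when $\mu<H$ and both hold when $\mu\geq H$.

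{\em Case $\mu<m$.} This includes the case $m=\infty$. Take $F_0,F_1$ from Corollary \ref{two}; both have members above $\mu$. They are disjoint, so one of them misses $\mu$, and (2) fails. For the same reason one of them misses cofinally many cardinals in $[\chi,\mu)$, and (3) fails. (The argument for (2) also applies to $\mu=\chi$.)

{\em Case $m\leq\mu<H$.} Choose $F$ with $\lambda_F>\mu$. Then $F$ misses $[m,\mu]$, so (2) fails. It also misses cofinally many cardinals below $\mu$; when $\mu=m$, this is Lemma \ref{shape}(2). So (3) fails.

{\em Case $\mu\geq H$.} Suppose $F$ has a member $\geq\mu$. Then $\lambda_F$ exists and $\lambda_F\leq H\leq\mu$. By Lemma \ref{shape}(1), $\mu\in F$, which proves (2). For (3) we need $F$ to contain a final segment of the cardinals below $\mu$. This is clear if $\lambda_F<\mu$. Otherwise $\lambda_F=H=\mu$. Then Lemma \ref{stepup} forces $\mu=m$, and Lemma \ref{shape}(2) applies.

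For (a), if $F=\Fail_\PP(\bK)$ misses a cardinal $\geq H$, then $\lambda_F$ does not exist, and we apply the second part of Proposition \ref{coding}. For (b), if $H>m$, then by Lemma \ref{stepup} $H$ is the supremum of at most $2^{2^\chi}$ smaller cardinals, and $2^{2^\chi}<m$. The first part of (c) is Lemma \ref{shape}(3). The second part follows from it and (b), since strongly compact cardinals are regular. \eop

\noindent{\bf Proof of Theorem \ref{interval}:} Suppose $V_\kappa\prec_{\Sigma_2}V$, so that $\kappa=\beth_\kappa$. Let $\chi=\LS(\bK)<\kappa$. We may assume that the data defining the codes and the class $\cD$ in Proposition \ref{coding} lie in $V_\kappa$. An embeddable code $A$ embeds in a member of $\cD$ of size at most $|A|+\chi$. So if $\theta=\beth_\theta$ and $V_\theta$ contains these data, then $V_\theta$ correctly identifies its nonembeddable codes and the sizes of their models.

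Hence there is an instance with no solution and with all models of size $\geq\mu$ iff some such $V_\theta$ satisfies that there is one. This is a $\Sigma_2$ statement with parameters in $V_\kappa$. If it is true, there is a witness in $V_\kappa$, and $\PP$ fails on $[\mu,\kappa)$. This proves $(*)_\kappa$.

Now assume $(*)_\kappa$ and that there is no measurable. Let $a$ be a set whose transitive closure has size $<\kappa$, and let $\varphi(a)$ be a true $\Sigma_2$ statement. We claim that $a\in V_\theta\models\varphi(a)$ for some $\theta=\beth_\theta<\kappa$.

Choose an infinite transitive set $t\ni a$ of size $\chi<\kappa$, and let the $k_\xi$ name its elements. Let $S$ say that $X$ is isomorphic to some $(V_\theta,\in)$ with $\theta=\beth_\theta$, that $Q$ is transitive, that the $k_\xi$ satisfy the atomic diagram of $(t,\in)$, and that $\varphi$ holds of the name of $a$. The standard models of $S$ are, up to isomorphism, the $V_\theta\supseteq t$ with $\theta=\beth_\theta$ that satisfy $\varphi(a)$. By reflection there is one. So the spectrum $F$ given by Proposition \ref{sospec} is nonempty. Applying $(*)_\kappa$ with $\mu=\chi$ to the class from Theorem \ref{realization}, we see that $F$ meets $[\chi,\kappa)$. This proves the claim.

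Taking $a$ to be any ordinal below $\kappa$ shows that $\kappa=\beth_\kappa$. So the claim applies to every $a\in V_\kappa$. By L\'evy absoluteness, $V_\theta\prec_{\Sigma_1}V$ whenever $\theta=\beth_\theta$. Therefore $\Sigma_2$ statements pass up from $V_\theta$ to $V_\kappa$ and from $V_\kappa$ to $V$. It follows that $V_\kappa\prec_{\Sigma_2}V$. \eop

\subsection{The possible values}\label{value}

Magidor \cite{Mag} showed that if a strongly compact cardinal is consistent, then it is consistent that the first measurable is strongly compact. In that model $\Hanf(\aleph_0)=m(\aleph_0)$, by Theorem \ref{main}. It is natural to guess that this equality is a theorem of ZFC. We show that the Hanf number can instead be pushed arbitrarily high while the first measurable stays fixed. The hypotheses below hold in $L[U]$; see \cite{Jech,SZ}.

\begin{theorem}\label{high}
Assume GCH, that $\square_\theta$ holds for all uncountable cardinals $\theta$, and that there is a measurable cardinal. Let $\kappa>m(\aleph_0)$ be a successor cardinal. After adding $\kappa^{++}$ Cohen subsets of $\kappa$, the first measurable is unchanged and $\Hanf(\aleph_0)\geq\kappa$.
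\end{theorem}

\pf The forcing preserves cofinalities and adds no sequences of length $<\kappa$, so the first measurable is unchanged. For functions from a linear order to itself, write $f\leq^*g$ if $f(x)\leq g(x)$ for all sufficiently large $x$. ``Increasing'' will mean weakly increasing. In the extension:
\begin{itemize}
\item[(i)] $2^\nu=\nu^+$ for infinite $\nu<\kappa$, and $2^\kappa=\kappa^{++}$.
\item[(ii)] There is a $\leq^*$-increasing, $\leq^*$-unbounded sequence $\langle f_\xi:\xi<\kappa^+\rangle$ of increasing functions in ${}^\kappa\kappa$, but no family of size $\kappa^+$ is $\leq^*$-cofinal in ${}^\kappa\kappa$.
\item[(iii)] For $\nu\in\{\kappa,\kappa^+\}$, no countably complete ultrafilter on $\nu$ contains all final segments.
\end{itemize}
Item (i) is standard. For (ii), each function in ${}^\kappa\kappa$ depends on at most $\kappa$ coordinates of the forcing, and does not dominate the Cohen function at any other coordinate. So no $\kappa^+$ functions are cofinal, and the first $\kappa^+$ Cohen functions are unbounded. Since any $\kappa$ functions are bounded by an increasing one, we can choose the $f_\xi$ by recursion.

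Item (iii) is Solovay's reflection argument. In the ground model, square gives a stationary set $Y\subseteq\nu$ of ordinals of cofinality $\omega$ that reflects at no ordinal of uncountable cofinality below $\nu$ \cite{CFM}. Countably closed forcing preserves this. Suppose $j$ is the ultrapower embedding of an ultrafilter violating (iii). Then $\delta=\sup j[\nu]$ is below $j(\nu)$ and has uncountable cofinality, so some club $C\subseteq\delta$ misses $j(Y)$. As $j$ is continuous at cofinality $\omega$, the set $j^{-1}[C]$ is unbounded in $\nu$ and closed under $\omega$-limits. So it meets $Y$, a contradiction.

Work in the extension, with $\chi=\aleph_0$. Let $S$ be the first order theory saying:
\begin{itemize}
\item $X$ is linearly ordered, and $L_0,L_1$ are nonempty subsets with no last element;
\item $f_\xi$ (for $\xi\in L_1$) and $d_\zeta$ (for $\zeta\in X$) are increasing maps from $L_0$ to $L_0$;
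\item $f_\xi\leq^*f_{\xi'}$ whenever $\xi<\xi'$.
\end{itemize}
Let $\cC=\cH(S)$. Let $\cD$ consist of the members of $\cC$ for which one of the following holds, where the functions need not belong to $R$:
\begin{itemize}
\item[$(\alpha)$] some $g:L_0\to L_0$ satisfies $f_\xi\leq^*g$ for all $\xi\in L_1$;
\item[$(\beta)$] there is a $\leq^*$-increasing family $\langle g_\xi:\xi\in L_1\rangle$ of maps from $L_0$ to $L_0$ such that each $d_\zeta$ is $\leq^*$ some $g_\xi$.
\end{itemize}
Then $(\cC,\cD)$ is an embedding problem. Let $F$ be its spectrum.

First, every $M\in\cC$ of size $<\kappa$ is in $\cD$. Let $\langle x_i:i<\nu\rangle$ be strictly increasing and cofinal in $L_0$, with $\nu$ regular. For $p\in{}^\nu\nu$ put $\tilde p(x)=x_{p(i)}$, where $i$ is least with $x\leq x_i$. The map $p\mapsto\tilde p$ preserves $\leq^*$, and every increasing map on $L_0$ lies below some $\tilde p$. By (i) there is a $\leq^*$-increasing cofinal sequence $\langle p_\gamma:\gamma<\nu^+\rangle$ in ${}^\nu\nu$. Let $\gamma(\xi)$ be least such that $f_\xi\leq^*\tilde p_{\gamma(\xi)}$; it is increasing in $\xi$. If its range is bounded in $\nu^+$, then $(\alpha)$ holds. Otherwise $g_\xi=\tilde p_{\gamma(\xi)}$ witnesses $(\beta)$.

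Second, let $M$ be the full member of $\cC$ with $X=\kappa^{++}$, $Q=\omega$, $L_0=\kappa$ and $L_1=\kappa^+$, in which the $f_\xi$ are as in (ii) and the $d_\zeta$ list all increasing functions on $\kappa$. Suppose $M\subseteq N\in\cD$. By Lemma \ref{filter} and (iii), $L_i^M$ is cofinal in $L_i^N$ for $i=0,1$. For $g:L_0^N\to L_0^N$, define $\hat g\in{}^\kappa\kappa$ by letting $\hat g(x)$ be the least element of $\kappa$ that is $\geq g(x)$. This operation preserves $\leq^*$. It sends $f_\xi^N$ to $f^M_\xi$ and $d_\zeta^N$ to $d^M_\zeta$ when the indices are in $M$.

If $N$ satisfies $(\alpha)$, then $\hat g$ bounds $\langle f_\xi:\xi<\kappa^+\rangle$. If $N$ satisfies $(\beta)$, then, since $\kappa^+$ is cofinal in $L_1^N$, the family $\{\hat g_\xi:\xi<\kappa^+\}$ is cofinal in ${}^\kappa\kappa$. Both contradict (ii), so $M$ is not embeddable.

Thus $\lambda_F$ exists and $\Hanf(\aleph_0)\geq\lambda_F\geq\kappa$. \eop

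\section{The Remaining Gap}

We finish by placing the results among the known examples, taking $\chi=\aleph_0$ for simplicity.

\medskip
{\bf Amalgamation:} The examples of Baldwin, Kolesnikov and Shelah \cite{BKS} and of \cite{KLH} change their behavior no later than $\beth_{\omega_1}$. Baldwin and Shelah \cite{BSh} found maximal models cofinally below the first measurable, and asked whether amalgamation can behave similarly. It can. Realizing the spectrum $F_0$ of Corollary \ref{two} gives a universal sentence of $L_{\omega_1,\omega}$, with joint embedding and no maximal models, that fails amalgamation in an infinite $\lambda$ exactly when $\lambda=2^\kappa$ for a strong limit $\kappa$ below the first measurable. If there is no measurable, amalgamation for this sentence holds and fails in arbitrarily large cardinals.

Vasey asked, in the list of questions in \cite{BB}, for a technique that transfers amalgamation downward. Lemma \ref{shape}(1) and Proposition \ref{coding} give one: amalgamation in $\lambda\geq m(\aleph_0)$ implies amalgamation in every cardinal of $[m(\aleph_0),\lambda]$.

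\medskip
{\bf Small cardinals:} Baldwin, Koerwien and Laskowski \cite[Question 4.0.2]{BKL} asked for an AEC for which the set of $n$ with nontrivial amalgamation in $\aleph_n$ is not an interval. In fact every pattern occurs.

\begin{cor}\label{alephn}
For every $Y\subseteq\omega$ there is a universal sentence of $L_{\omega_1,\omega}$, with joint embedding and no maximal models, that fails amalgamation in an infinite $\lambda$ iff $\lambda=\aleph_n$ for some $n\in Y$.
\end{cor}

\pf Take unary predicates $R_n$ for $n<\omega$. Call a structure an {\em $n$-set} if all its elements satisfy $R_n$ and no other predicate. Let $\cC$ consist of the $n$-sets of size $\leq\aleph_n$, and $\cD$ of the $n$-sets of size $<\aleph_n$, in both cases for $n\in Y$. Finiteness and each bound $\leq\aleph_n$ can be imposed by an $L_{\omega_1,\omega}$-sentence with extra symbols \cite{Mor}. So $(\cC,\cD)$ is a small embedding problem, and its spectrum is $\{\aleph_n:n\in Y\}$. Apply Theorem \ref{realization}. \eop

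{\bf Joint embedding:} The lower bound in Theorem \ref{main}(3) for JEP is due to Boney and Souldatos \cite{BoSo}. They left open the corresponding bound for amalgamation, and transfer from a single cardinal for either property. They also asked whether an AEC can fail JEP eventually below the first measurable and yet have it in some cardinal above. When $\LS(\bK)$ is below that measurable, Lemma \ref{shape}(1) and (2) show that it cannot.

\medskip
{\bf Categoricity:} The recent preprint \cite{OAI} announces a proof in ZFC of Shelah's eventual categoricity conjecture. Theorem \ref{main} shows that, if ZFC is consistent, the analogous statement for amalgamation has no such proof.

\medskip
We have determined when the Hanf number exists, but Section \ref{value} shows that the first measurable does not determine its value. Also, none of our sentences is complete. This leaves the following.

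\begin{question}
\begin{enumerate}
\item What is the consistency strength of $\Hanf(\aleph_0)=m(\aleph_0)<\infty$? What is $\Hanf(\aleph_0)$ in $L[U]$?
\item Which spectra are realized by complete sentences of $L_{\omega_1,\omega}$? Does a Hanf number for their amalgamation require a measurable cardinal?
\end{enumerate}
\end{question}

\begin{thebibliography}{99}

\bibitem{Bal} J. T. Baldwin, {\em Categoricity}, University Lecture Series 50, American Mathematical Society, 2009.

\bibitem{BB} J. T. Baldwin and W. Boney, Hanf numbers and presentation theorems in AECs, in {\em Beyond First Order Model Theory} (J. Iovino, ed.), Chapman and Hall/CRC, 2017. arXiv:1511.02935.

\bibitem{BKL} J. T. Baldwin, M. Koerwien and M. C. Laskowski, Disjoint amalgamation in locally finite AEC, {\em Journal of Symbolic Logic} 82 (2017).

\bibitem{BKS} J. T. Baldwin, A. Kolesnikov and S. Shelah, The amalgamation spectrum, {\em Journal of Symbolic Logic} 74 (2009), 914--928.

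\bibitem{BSh} J. T. Baldwin and S. Shelah, Hanf numbers for extendibility and related phenomena, arXiv:2111.01704.

\bibitem{BoSo} W. Boney and I. Souldatos, A lower bound for the Hanf number for joint embedding, arXiv:1808.03017.

\bibitem{CFM} J. Cummings, M. Foreman and M. Magidor, Squares, scales and stationary reflection, {\em Journal of Mathematical Logic} 1 (2001), 35--98.

\bibitem{Gro} R. Grossberg, Classification theory for abstract elementary classes, in {\em Logic and Algebra} (Y. Zhang, ed.), Contemporary Mathematics 302, American Mathematical Society, 2002, 165--204.

\bibitem{Jech} T. Jech, {\em Set Theory}, third edition, Springer, 2003.

\bibitem{KLH} A. Kolesnikov and C. Lambie-Hanson, The Hanf number for amalgamation of coloring classes, {\em Journal of Symbolic Logic} 81 (2016). arXiv:1409.2508.

\bibitem{KoSh} O. Kolman and S. Shelah, Categoricity and amalgamation for AEC and $\kappa$ measurable, arXiv:math/9602216.

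\bibitem{LR} M. Lieberman and J. Rosick\'y, Hanf numbers via accessible images, {\em Logical Methods in Computer Science} 13(2:11) (2017). arXiv:1610.07816.

\bibitem{Mag} M. Magidor, How large is the first strongly compact cardinal? or A study on identity crises, {\em Annals of Mathematical Logic} 10 (1976), 33--57.

\bibitem{Mor} M. Morley, Omitting classes of elements, in {\em The Theory of Models}, North-Holland, 1965, 265--273.

\bibitem{OAI} OpenAI, Eventual categoricity for abstract elementary classes, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{SZ} E. Schimmerling and M. Zeman, Square in core models, {\em Bulletin of Symbolic Logic} 7 (2001), 305--314.

\end{thebibliography}

\end{document}
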